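\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FJ}{\mathcal{FJ}}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
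\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\vi}{\varphi}
\newcommand{\bbox}{\mathop{\boxplus}}

\title[Non-vanishing of non-tempered Fourier--Jacobi periods]{Automorphic ascent and the non-vanishing of non-tempered Fourier--Jacobi periods on $\Mp_{2n}\times\Sp_{2m}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of a symplectic or metaplectic group over a number field, with an arbitrary global $A$-parameter $M$. Let $N$ be a parameter obtained by increasing the dimension of every $\SL_2$-factor of $M$ by one and adding a tempered parameter. We prove that $\pi$ has a non-zero Fourier--Jacobi period with a square-integrable automorphic representation of parameter $N$. This establishes the existence assertion of the non-tempered Gan--Gross--Prasad conjecture for these pairs, in all ranks and for every $\SL_2$-type. There is no genericity assumption, local condition or hypothesis on central $L$-values. We deduce that every tempered parameter of the appropriate type occurs in the cuspidal Fourier--Jacobi branching of every cuspidal representation.
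\end{abstract}
\maketitle

\section{\textbf{Introduction}}

\head{Motivation and context}
The global Gan--Gross--Prasad (GGP) conjecture \cite{GGP1} and its non-tempered form \cite{GGP2} have two halves. The first says that a non-zero period imposes conditions on the $A$-parameters. The second says that non-zero periods exist when these conditions hold. For symplectic-metaplectic pairs, Haan \cite{H} proved the first half for tempered parameters and for two non-tempered families.

This paper is about the second half, where one has to produce a representation and show that an integral does not vanish. We do this for a class of pairs in which the smaller member can be any cuspidal representation.

\head{Fourier--Jacobi periods}
Let $F$ be a number field with adele ring $\A$, and fix a non-trivial character $\psi$ of $F\backslash\A$. Let $W_k$ be the symplectic space of dimension $2k$. We write $G_k$ for one of the series $\Sp(W_k)$, $\Mp(W_k)$, and $G'_k$ for the other.

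The Fourier--Jacobi coefficient of depth $\ell$ sends an automorphic form $\vi$ on $G_k$ and a Schwartz function $\Phi$ to an automorphic function $D^\psi_\ell(\vi,\Phi)$ on $G'_{k-\ell}$ (see \S\ref{ss:fj}). If $m\ge n$, $\vi$ is automorphic on $G'_m$ and $\phi$ is a cusp form on $G_n$, the Fourier--Jacobi period is the absolutely convergent integral
\[
\FJ_\psi(\vi,\phi,\Phi)=\int_{[\Sp(W_n)]}D^{\psi^{-1}}_{m-n}(\vi,\Phi)(g)\,\phi(g)\,dg .
\]
We call a pair of representations \emph{distinguished} if this period, formed with the representation of larger rank in the first position, is not identically zero on it.

\head{The global GGP conjecture}
Let $[d]$ be the irreducible representation of $\SL_2(\mathbb C)$ of dimension $d+1$, and put $[-1]=0$. For a discrete global $A$-parameter $N$, let $\Pi_N$ be the set of irreducible square-integrable automorphic representations with parameter $N$. A pair $(M,N)$ is \emph{relevant} if it can be written as $M=\bbox_i\tau_i\boxtimes[e_i]$, $N=\bbox_i\tau_i\boxtimes[d_i]$ with $d_i,e_i\ge-1$ and $|d_i-e_i|=1$. If $M$ is the symplectic parameter of the two, put
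\[
L(z,M,N)=L(z,N,M)=\frac{L(z+\frac12,M\times N)}{L(z+1,\Sym^2M)\,L(z+1,\wedge^2N)} .
\]

\begin{con}[the existence assertion of {\cite[Conjecture 9.1]{GGP2}}]\label{conj}
Let $(M,N)$ be a relevant pair with non-empty packets and $L(0,M,N)\neq0$. Then $\Pi_M\times\Pi_N$ contains a distinguished pair.
\end{con}

For $N=\bbox_i\tau_i\boxtimes[d_i]$ with all $d_i\geq0$, put
\[
N^{\pm}=\bbox_i\tau_i\boxtimes[d_i\pm1].
\]
We call the relevant pair $(N^-,N)$ \emph{one-sided}. Equivalently, $(M,N)$ is one-sided if $N=M^+\boxplus Y$ with $Y$ tempered. For such pairs the central values in $L(z,M,N)$ cancel (cf.\ \cite[Theorem 9.7]{GGP2}), so Conjecture~\ref{conj} predicts a non-zero period whatever those values are.

\head{Known results}
The first one-sided example is the Saito--Kurokawa lifting \cite{PS}, where $M=\tau$ is cuspidal on $\mathrm{PGL}_2$ and $N=\tau\boxtimes[1]\boxplus\mathbf 1$. The Ikeda lifting \cite{Ik} gives others. Ginzburg, Jiang and Soudry \cite{GJS} treated the same shape for a cuspidal $\tau$ of symplectic type on $\GL_{2n}$, assuming $L(\frac12,\tau)\neq0$. They did so by composing two descents in the sense of \cite{GRS}. Liu \cite{Liu} extended their result to parameters built from one such block $\tau\boxtimes[d]$, under hypotheses on the Fourier coefficients of the given representation. These two papers are the closest to ours.

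More recently, Haan and Kwon \cite{HK1,HK2} have treated non-tempered families in which the smaller group has rank one. Boisseau \cite{Boi} has constructed non-zero periods for $\GL_n\times\GL_{n+1}$. Chen, Chong and Wang \cite{CCW} have proved local existence for $p$-adic Bessel models.

\head{Main results}
In the three theorems, $m>n\geq1$, $M$ is a discrete global $A$-parameter of $G_n$, and $Y$ is a tempered parameter, possibly zero, such that $N=M^+\boxplus Y$ is a discrete global $A$-parameter of $G'_m$.

\begin{main}\label{A}
For every cuspidal $\pi\in\Pi_M$ there is $\sigma\in\Pi_N$ such that $(\sigma,\pi)$ is distinguished. In particular, Conjecture~\ref{conj} holds for $(M,N)$ whenever $\Pi_M$ has a cuspidal member.
\end{main}

We call $\sigma$ an \emph{ascent} of $\pi$. The conjecture asks for one distinguished pair, and the theorem gives a partner for each cuspidal member of $\Pi_M$. The ascent may be residual. Passing to its cuspidal support gives a statement about cusp forms alone.

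\begin{main}\label{B}
Write $M=\bbox_i\tau_i\boxtimes[e_i]$ with $e_i\ge0$, and let $\pi\in\Pi_M$ be cuspidal. There are signs $\epsilon_i=\pm1$ and an irreducible \emph{cuspidal} representation $\sigma$ of some $G'_{m_0}$, with parameter
\[
Y\boxplus\bbox_i\tau_i\boxtimes[e_i+\epsilon_i],
\]
such that $(\sigma,\pi)$ is distinguished.
\end{main}

If $\pi$ lives on $\Sp(W_n)$, then $Y$ can be any discrete tempered parameter of symplectic type. If $\pi$ lives on $\Mp(W_n)$, then $Y$ is of orthogonal type, and only its determinant and the parity of its dimension are prescribed.

Both theorems rest on the following construction of residual representations.

\begin{main}[Proposition~\ref{p:res}]\label{C}
Write $N=\bbox_i\tau_i\boxtimes[d_i]$, and let $\pi\in\Pi_M$ be cuspidal. The Eisenstein series attached to the cuspidal datum $(\bigotimes_i\tau_i)\otimes\bar\pi$ has a non-zero square-integrable iterated residue with parameter $N^+$. This residue has a degenerate Whittaker coefficient which pairs non-trivially with $\pi$.
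\end{main}

The residual representations in \cite{GJS}, \cite{Liu} and \cite[Theorem 1]{H} are studied under the assumption that a central value is non-zero. Theorem~\ref{C} needs no such assumption.

The proofs do not use the trace formula. The endoscopic classification \cite{Ar2,GI} is needed only to know that every cuspidal $\pi$ has a parameter. We do not prove Conjecture~\ref{conj} for pairs in which summands move in both directions, which include the tempered pairs of positive rank. Nor do we prove that the ascent is unique.

\head{Strategy of the proofs}
The plan of composing two descents is taken from \cite{GJS}. Let $q$ be the sum of the degrees of the cuspidal constituents of $N$.

\textbf{Step 1: A residue that survives central zeros.}
When $N$ has several summands, the expected poles of the intertwining operators can be cancelled by zeros of partial $L$-functions, both central and trivial. We take the residues in decreasing order of the $d_i$, and we detect them by a Whittaker coefficient of the constant term along $\GL_q$. The Casselman--Shalika denominators of this coefficient cancel all the unwanted zeros exactly. This is the main new point.

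\textbf{Step 2: From that coefficient to two descents.}
The coefficient of Step 1 belongs to the partition $(q,q,1^{2n})$. We connect it to a composite of two Fourier--Jacobi coefficients by root exchange \cite{GRS}, organized by the deformation method of Gomez, Gourevitch and Sahi \cite{GGS}. In the metaplectic case we also use an argument of Jiang, Liu and Savin \cite{JLS}. Each step keeps track of the pairing with $\pi$.

\textbf{Step 3: The intermediate descent.}
An unramified computation and the tower formula of \cite{GRS} show that the first of the two descents is square-integrable with parameter $N$. One of its summands is the ascent.

\head{Organization of the paper}
Section~\ref{s:prelim} sets up the notation, and Section~\ref{s:jac} contains the unramified computation. Sections~\ref{s:res} and~\ref{s:two} carry out Steps 1 and 2. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s:ggp}.

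\section{\textbf{Preliminary}}\label{s:prelim}

\subsection{Notation}
For an algebraic group $H$ put $[H]=H(F)\backslash H(\A)$. For $\alpha\in F^\times$ put $\psi_\alpha(x)=\psi(\alpha x)$. Automorphic forms on metaplectic groups are genuine, and unipotent groups are lifted canonically to the cover. An irreducible square-integrable automorphic representation is identified with its space of smooth vectors. These have uniform moderate growth.

We identify $\mathfrak{sp}(W)$ with $\Sym^2W$ and write its elements as products of vectors. If $u,v$ belong to a basis of an isotropic subspace, then $uv^*$ denotes the element that sends $v$ to $u$ and kills the other basis vectors. For an isotropic subspace $Z$ of dimension $j$, its stabilizer is $P(Z)$ or $P_j$, and $\vi_{P(Z)}$ is the constant term. We use $\times$ and $\rtimes$ for normalized induction, and $\chi(b)$ for the character $\chi\circ\det$ of $\GL_b$.

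\subsection{Fourier--Jacobi coefficients}\label{ss:fj}
Write $W_k=X\oplus W_{k-\ell}\oplus X^*$, where $X$ is isotropic with basis $e_1,\dots,e_\ell$ and $\ell\geq1$. Let $U_\ell$ be the unipotent radical of the stabilizer of the flag $\langle e_1\rangle\subset\langle e_1,e_2\rangle\subset\dots\subset X$. In the mixed model, the Weil representation $\omega_{\psi,W_k}$ consists of Schwartz functions on $X^*(\A)$ with values in $\omega_{\psi,W_{k-\ell}}$. The group $U_\ell\rtimes\Mp(W_{k-\ell})$ acts on the fibre at $e_\ell^*$. Let $\nu_\psi$ be this action twisted by a generic character of $U_\ell\cap\GL(X)$.

Thus $e_\ell W_{k-\ell}+Fe_\ell^2$ acts through the Heisenberg representation, the root groups of the $e_ie_{i+1}^*$ act by non-trivial characters, and the other root groups of $U_\ell$ act trivially. With $\theta_\Phi$ the theta series of $\Phi\in\nu_\psi$, put
\[
D_\ell^\psi(\vi,\Phi)(g)=\int_{[U_\ell]}\vi(ug)\,\theta_\Phi(ug)\,du .
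\]
Put $D_0^\psi(\vi,\Phi)=\vi\theta_\Phi$, and $D_\ell^\psi=0$ for $\ell>k$. Changing the generic character, or replacing $\psi$ by $\psi_{\alpha^2}$, amounts to conjugation by a rational torus element and affects none of our statements.

We shall use the standard unfolding of a theta series. Suppose that a unipotent group $U$ acts through a surjection onto the Heisenberg group of a symplectic space $\mathbb W$. Let $\mathbb L\subset\mathbb W$ be isotropic, and let $U^0\subset U$ be the preimage of $\mathbb L^\perp$. For $\Phi_1\in\mathcal S(\mathbb L^*(\A))$ and $\Phi_2$ in the Weil representation of $\mathbb L^\perp/\mathbb L$, we have
\begin{equation}\label{e:theta}
\int_{[U]}\vi(ug)\theta_{\Phi_1\otimes\Phi_2}(ug)\,du=\int_{\mathbb L^*(\A)}\Phi_1(y)\int_{[U^0]}\vi(ugy)\theta_{\Phi_2}(ug)\,du\,dy .
\end{equation}
Here $y$ is lifted to $U(\A)$, and $g$ normalizes $U$ and preserves $\mathbb L$, with determinant one on $\mathbb L$. By letting $\Phi_1$ approximate the delta function, we see that vanishing statements pass from the left side to the inner integral on the right.

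\subsection{Global $A$-parameters}\label{ss:par}
A \emph{parameter} of $G_k$ is a formal sum $\Psi=\bbox_i\tau_i\boxtimes[d_i]$, where $d_i\geq0$ and $\tau_i$ is a self-dual cuspidal representation of $\GL_{r_i}(\A)$. For $\Sp(W_k)$ the summands are orthogonal, the total dimension is $2k+1$ and the determinant is trivial. For $\Mp(W_k)$ the summands are symplectic and the total dimension is $2k$. The parameter is \emph{discrete} if its summands are distinct, and \emph{tempered} if all $d_i=0$.

A representation \emph{has parameter} $\Psi$ if, at almost every place, its Satake parameter is that of the sum of the $\tau_i|\cdot|^{d_i/2-j}$, $0\le j\le d_i$. On $\Mp$ this depends on an additive character. Relative to $\psi$, the representation $\omega_{\psi,W_k}$ has parameter $\mathbf 1\boxtimes[2k-1]$. The packets in the introduction are taken relative to $\psi$. If $\pi$ has parameter $M$ relative to $\psi$, then $\bar\pi$ has parameter $M$ relative to $\psi^{-1}$. In Theorem~\ref{C}, the parameter $N^+$ is accordingly relative to $\psi^{-1}$.

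Put $q(\Psi)=\sum_ir_i$, and let $\omega(\Psi)$ be the product of the central characters of the $\tau_i$. If $\tau_i$ is of symplectic type, then $r_i$ is even and its central character is trivial \cite{JS2}. Hence a parameter of a symplectic group has $q(\Psi)$ odd and $\omega(\Psi)=\mathbf 1$.

For the rest of the paper we fix $M$, $N$ and a cuspidal $\pi\in\Pi_M$ as in the main theorems. We write
\[
N=\bbox_{i=1}^p\tau_i\boxtimes[d_i],\qquad 0\le d_1\le\dots\le d_p,\qquad z_i=\frac{d_i+1}{2},\qquad q=q(N).
\]
Then $M=N^-$, and $q=\dim N-\dim M$ is odd. Every orthogonal $\tau_i$ occurs in whichever of $M,N$ belongs to the symplectic group, so $\omega(N)=\mathbf 1$. Thus $N^+$ is a parameter of $G_{n+q}$. Put $\ell=n+q-m$ and $\ell'=m-n$. Then
\begin{equation}\label{e:depths}
(\ell,\ell')=\Bigl(\frac{q-1}2,\frac{q+1}2\Bigr)\ \text{ if }G=\Sp,\qquad
(\ell,\ell')=\Bigl(\frac{q+1}2,\frac{q-1}2\Bigr)\ \text{ if }G=\Mp .
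\end{equation}
We have $q\geq3$. Indeed, $q=1$ would give $m=n$ if $G=\Mp$, and would make $\pi$ trivial if $G=\Sp$.

\section{\textbf{Jacquet modules of unramified representations}}\label{s:jac}

In this section, parameters of a metaplectic $G_k$ are relative to $\psi^{-1}$, and those of a metaplectic $G'_k$ are relative to $\psi$.

Let $v\nmid2$ be a finite place. For a smooth representation $\rho$ of $G_k(F_v)$, let $J_j(\rho)$ be the space of $U_j(F_v)$-coinvariants of $\rho\otimes\nu_\psi$. Put $J_0(\rho)=\rho\otimes\omega_\psi$, and $J_j(\rho)=0$ for $j>k$. These functors are exact, and $D_j^\psi$ factors through $J_j$. We use the Leibniz rule of \cite[Theorem 6.1, Propositions 6.6 and 6.7]{GRS}; see also \cite[\S3]{H}. For $j\ge1$, it says that $J_j(\chi(b)\rtimes\rho)$ has a filtration with the two quotients
\begin{equation}\label{e:leib}
(\chi|\cdot|^{1/2})(b)\rtimes J_j(\rho),\qquad \chi(b-1)\rtimes J_{j-1}(\rho).
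\end{equation}
The same holds with $\psi_\alpha$ in place of $\psi$, up to a quadratic twist.

For a parameter $\Psi$ of $G_k$, put $\ell(\Psi)=\lfloor q(\Psi)/2\rfloor$ if $G=\Sp$, and $\ell(\Psi)=\lceil q(\Psi)/2\rceil$ if $G=\Mp$. By \eqref{e:depths}, $\ell(N^+)=\ell$.

\begin{prop}\label{p:local}
Let $\rho$ be an irreducible square-integrable automorphic representation of $G_k(\A)$ with parameter $\Psi$.
\begin{enumerate}
\item $D_j^{\psi}$ vanishes on $\rho$ for $j>\ell(\Psi)$.
\item Suppose that $q(\Psi)$ is odd and $\omega(\Psi)=\mathbf 1$. For almost all $v$, the spherical Hecke algebra at $v$ acts on the spherical vectors of $D^\psi_{\ell(\Psi)}(\rho)$ through the Satake parameter of $\Psi^-$. If moreover $G=\Mp$ and $\alpha$ is not a square, then $D^{\psi_\alpha}_{\ell(\Psi)}$ vanishes on $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be a place at which all data are unramified and $\omega(\Psi)_v=\mathbf 1$. There are infinitely many such places, and in (2) almost all places qualify. The local parameter is a sum of $q(\Psi)$ blocks $\chi\boxtimes[e]$, with $\chi$ an unramified character.

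We arrange these blocks in pairs $\chi\boxtimes[e]$, $\chi^{-1}\boxtimes[e']$ with $e\equiv e'\pmod 2$. The blocks with $\chi^2\ne\mathbf 1$, and all blocks coming from a symplectic $\tau_i$, can be paired within their own $\tau_i$. For the remaining blocks, $e$ has a fixed parity. An even number of them have $\chi\neq\mathbf 1$, since $\omega(\Psi)_v=\mathbf 1$. So all blocks are paired, except for one block $\mathbf 1\boxtimes[e_0]$ when $q(\Psi)$ is odd.

To each pair attach the character $(\chi|\cdot|^{(e-e')/4})(b)$, where $b=(e+e')/2+1$. Comparing Satake parameters, we find that $\rho_v$ is a subquotient of
\[
\chi_1(b_1)\times\dots\times\chi_a(b_a)\rtimes\rho_0,\qquad a=\lfloor q(\Psi)/2\rfloor .
\]
If $G=\Sp$, then $\rho_0$ is the trivial representation of $\Sp_{e_0}$. If $G=\Mp$ and $q(\Psi)$ is odd, it is the even part of $\omega_{\psi^{-1}}$ on $\Mp_{e_0+1}$. If $G=\Mp$ and $q(\Psi)$ is even, it is the genuine character of $\Mp_0$.

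In the first and third cases, $J_j(\rho_0)=0$ for $j\geq1$. In the second case, the mixed model shows that $J_j(\rho_0)=0$ for $j\geq2$ and that $J_1(\rho_0)$ is the trivial representation. It also shows that the analogue of $J_1(\rho_0)$ for $\psi_\alpha$ is zero unless $\alpha$ is a square in $F_v$. Each application of \eqref{e:leib} lowers the depth by at most one. This proves (1).

At depth $\ell(\Psi)$, only the term in which the depth drops every time survives. In the situation of (2) it is
\[
\chi_1(b_1-1)\times\dots\times\chi_a(b_a-1)\rtimes\rho_0',
\]
where $\rho_0'=\omega_\psi$ if $G=\Sp$ and $\rho_0'$ is trivial if $G=\Mp$. This representation has a line of spherical vectors, with the Satake parameter of $\Psi^-$. The first assertion of (2) follows by exactness. For the second, choose $v$ at which $\alpha$ is not a square.
\end{proof}

\section{\textbf{Residual representation}}\label{s:res}

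Let $P$ be the standard parabolic subgroup of $G_{n+q}$ with Levi factor $\GL_{r_1}\times\dots\times\GL_{r_p}\times G_n$. For a $K$-finite flat section $\xi$ of
\[
\tau_1|\cdot|^{s_1}\times\dots\times\tau_p|\cdot|^{s_p}\rtimes\bar\pi ,
\]
let $E(\xi,s)$ be the Eisenstein series. We work at the point $z=(z_1,\dots,z_p)$. Note that $z_1\le\dots\le z_p$, which is the opposite of the Langlands order.

Given a meromorphic function of $s$, we expand it as a Laurent series in $s_p-z_p$, the other variables being generic. We then expand each coefficient in $s_{p-1}-z_{p-1}$, and so on. A \emph{polar coefficient} is the coefficient of a monomial in which all $p$ exponents are negative. Only finitely many of them are non-zero. The \emph{iterated residue} is the one in which all exponents are $-1$. The polar coefficients of $E(\xi,s)$ are automorphic forms. They are iterated residues of the Eisenstein series of holomorphic sections.

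For $I\subset\{1,\dots,p\}$ put
\[
N_I=\bbox_{i\notin I}\tau_i\boxtimes[d_i+1]\ \boxplus\ \bbox_{i\in I}\tau_i\boxtimes[d_i-1].
\]

\begin{lem}\label{l:neg}
A polar coefficient of $E(\xi,s)$ generates a finite sum of irreducible square-integrable representations with parameter $N^+$. Let $\vi$ belong to one of them. Then
\[
\vi_{P_j}=\sum_I\vi_I,
\]
where $I$ runs over the subsets with $\sum_{i\in I}r_i=j$, and the $\vi_I$ have the following properties.
\begin{enumerate}
\item Under the positive scalars $a$ of $\GL_j$, the function $\delta_{P_j}^{-1/2}\vi_I$ is a polynomial in $\log|a|$ times $|a|^{-\sum_{i\in I}r_iz_i}$.
\item As a function on $G_{n+q-j}$, it lies in a finite sum of square-integrable representations with parameter $N_I$.
\end{enumerate}
\end{lem}

\begin{proof}
The cuspidal components of $E(\xi,s)$ are sums of terms $M(w,s)\xi$, where $w$ is a signed permutation of the $p$ blocks \cite[II.1.7]{MW2}. We claim that $M(w,s)\xi$ has no non-zero polar coefficient unless $w$ changes all the signs.

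Let $i$ be the largest index whose sign is not changed. Write $w=w'w''$, where $w''$ fixes the first $i$ blocks and puts the others in their final signs and relative order. Then $M(w'',s)$ depends only on $s_{i+1},\dots,s_p$. The operator $M(w',w''s)$ is a product of rank-one operators of two kinds.

Those of the first kind involve a variable $s_k$ with $k<i$. They are holomorphic near $(s_1,\dots,s_{i-1},z_i,\dots,z_p)$ when $s_1,\dots,s_{i-1}$ are generic. Those of the second kind interchange $\tau_i|\cdot|^{s_i}$ and $\tau_j|\cdot|^{-s_j}$, with $j>i$, inside a general linear group. Here $z_i+z_j\geq1$. By \cite{MW1}, such an operator is holomorphic at this point unless $z_i+z_j=1$ and $\tau_i\simeq\tau_j$. That would force $d_i=d_j=0$ and contradict the discreteness of $N$.

Hence every iterated Laurent coefficient of $M(w,s)\xi$ in $s_p,\dots,s_{i+1}$ is holomorphic along $s_i=z_i$. This proves the claim.

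The cuspidal components of a polar coefficient are therefore built from $\bar\pi$ and the blocks $\tau_i|\cdot|^{-z_i}$ in some order, possibly with logarithmic factors. All the exponents are negative, so the form is square-integrable \cite[I.4.11]{MW2}. Its Satake parameters are those of $M$ together with the $\tau_i|\cdot|^{\pm z_i}$, which is $N^+$.

Finally, let $\vi_I$ be the part of $\vi_{P_j}$ whose cuspidal support on $\GL_j$ consists of the blocks indexed by $I$. Then (1) is clear. The exponents on $G_{n+q-j}$ are again negative, which gives (2). These properties pass from $K$-finite to smooth vectors by continuity.
\end{proof}

Let $\chi$ be a character of $[U_q]$ which is generic on $U_q\cap\GL_q$ and trivial on the unipotent radical of $P_q$. For an automorphic form $\vi$ on $G_{n+q}$ and $\phi\in\pi$, put
\[
\Lambda(\vi,\phi)=\int_{[\Sp(W_n)]}\int_{[U_q]}\vi(ug)\chi(u)^{-1}\phi(g)\,du\,dg .
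\]

\begin{prop}\label{p:res}
Among the irreducible representations of Lemma~\ref{l:neg} there is one, $\cE$, such that $\Lambda$ is non-zero on $\cE\times\pi$.
\end{prop}

\begin{proof}
Suppose that there is none, and fix $\phi\neq0$ in $\pi$.

\textbf{Step 1: Isolating one term.}
The constant term of $E(\xi,s)$ along $P_q$ is a sum of Eisenstein series on $\GL_q$, one for each choice $\epsilon\in\{\pm1\}^p$ of signs of the blocks. Accordingly $\Lambda(E(\xi,s),\phi)=\sum_\epsilon\Lambda_\epsilon(\xi,s)$. Translation by a positive scalar $a\in\GL_q$ multiplies $\Lambda_\epsilon$ by $\delta_{P_q}^{1/2}(a)|a|^{\sum\epsilon_ir_is_i}$. At $s=z$, the exponent for $\epsilon=(-1,\dots,-1)$ is strictly smaller than all the others. Call that term $\Lambda_-$. By the linear independence of exponential polynomials, all polar coefficients of $\Lambda_-(\xi,s)$ vanish, for every $K$-finite $\xi$.

\textbf{Step 2: The Euler product.}
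Let $S$ be a finite set of places outside which all data are unramified, and let $\xi=\xi_S\otimes\xi^S$ with $\xi^S$ the normalized spherical vector. The term $\Lambda_-$ is an intertwining operator followed by a Jacquet integral on $\GL_q$. The intertwining operator takes the blocks to
\[
\tau_p|\cdot|^{-s_p},\ \dots,\ \tau_1|\cdot|^{-s_1},
\]
in this order. Write $L_{ij}(s)=L^S(s,\tau_i\times\tau_j)$. Let $\varrho=\wedge^2$ if $G=\Sp$, and $\varrho=\Sym^2$ if $G=\Mp$. The formulas of Gindikin--Karpelevich and Casselman--Shalika give $\Lambda_-(\xi,s)=R(s)\Lambda_S(\xi_S,s)$, where
\[
R(s)=\prod_i\frac{L^S(s_i,\tau_i\times M)\,L^S(2s_i,\tau_i,\varrho)}{L^S(s_i+1,\tau_i\times M)\,L^S(2s_i+1,\tau_i,\varrho)}
\ \prod_{i<j}\frac{L_{ij}(s_i+s_j)}{L_{ij}(s_i+s_j+1)\,L_{ij}(s_i-s_j+1)} .
\]
Far in the positive chamber, the local factor is
\[
\Lambda_S(\xi_S,s)=\int_{U_P(F_S)}\lambda\bigl(\xi_{S,s}(w_0u)\bigr)\chi(u)^{-1}du .
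\]
Here $U_P$ is the unipotent radical of $P$, and $Pw_0U_P$ is the open cell. The non-zero functional $\lambda$ is the product of Whittaker functionals on the $\tau_i$ and the pairing with $\phi$.

\textbf{Step 3: The iterated residue of $R$ is non-zero.}
Since $M=\bbox_j\tau_j\boxtimes[d_j-1]$, telescoping gives
\[
\frac{L^S(s,\tau_i\times M)}{L^S(s+1,\tau_i\times M)}=\prod_{j=1}^p\frac{L_{ij}(s+1-z_j)}{L_{ij}(s+z_j)} .
\]
The factors with $d_j=0$ are equal to $1$. Hence $R(s)=\prod_iu_i(s_i)\prod_{i<j}v_{ij}(s_i,s_j)$, where
\begin{align*}
u_i(s_i)&=\frac{L^S(2s_i,\tau_i,\varrho)}{L^S(2s_i+1,\tau_i,\varrho)}\prod_{j\le i}\frac{L_{ij}(s_i+1-z_j)}{L_{ij}(s_i+z_j)},\\
v_{ij}(s_i,s_j)&=\frac{L_{ij}(s_i+1-z_j)}{L_{ij}(s_i+1-s_j)}\cdot\frac{L_{ij}(s_i+s_j)}{L_{ij}(s_i+z_j)}\cdot\frac1{L_{ij}(s_i+s_j+1)} .
\end{align*}
We use the following facts \cite{JS1,Sh}. All these $L$-functions are finite and non-zero at real points $>1$. At the point $1$, the function $L_{ij}$ has a simple pole if $\tau_i\simeq\tau_j$, and is finite and non-zero otherwise.

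The factors $L_{ij}(s_i+1-z_j)$ with $j>i$ may vanish at $s_i=z_i$. But $s_j$ is specialized before $s_i$, and
\[
v_{ij}(s_i,z_j)=L_{ij}(s_i+z_j+1)^{-1}
\]
is finite and non-zero at $s_i=z_i$.

In $u_i$, all arguments at $s_i=z_i$ are $\geq1$. For $j<i$, an argument can equal $1$ only if $d_j=d_i$, and then $\tau_j\not\simeq\tau_i$. If $d_i\geq1$, the only singular factor is $L_{ii}(s_i+1-z_i)$, which has a simple pole. If $d_i=0$, the factors with $j\le i$ are equal to $1$. In that case $\tau_i$ is a summand of $N$, so it is symplectic if $G=\Sp$ and orthogonal if $G=\Mp$, and $L^S(2s_i,\tau_i,\varrho)$ has a simple pole.

So every $u_i$ has a simple pole at $z_i$, and the iterated residue of $R$ is non-zero.

\textbf{Step 4: The places in $S$.}
The functionals $\Lambda_S(\cdot,s)$ form a meromorphic family of continuous functionals on the smooth vectors of the compact picture; for the archimedean places see \cite[Chapters 10 and 15]{Wa}. By Step 1 and density, the polar coefficients of $R(s)\Lambda_S(\cdot,s)$ are zero as functionals. By Taylor expansion, the iterated residue of $R(s)\Lambda_S(\xi_{S,s},s)$ is then zero for every smooth holomorphic section $\xi_{S,s}$.

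Now take the section supported in the open cell with $\xi_{S,s}(w_0u)=\eta(u)x$. Here $\lambda(x)\neq0$, and $\eta\in C_c^\infty(U_P(F_S))$ satisfies $\int\eta\chi^{-1}\neq0$. This section is entire, and $\Lambda_S(\xi_{S,s},s)$ is a non-zero constant. This contradicts Step 3.
\end{proof}

This proves Theorem~\ref{C}. We fix $\cE$ from now on.

\section{\textbf{Non-vanishing of a composite of two descents}}\label{s:two}

For $\alpha\in F^\times$, $\vi\in\cE$ and $\phi\in\pi$, put
\[
\mathcal C_\alpha(\vi,\Phi,\Phi',\phi)=\int_{[\Sp(W_n)]}D_{\ell'}^{\psi_{-\alpha}}\bigl(D_\ell^{\psi_\alpha}(\vi,\Phi),\Phi'\bigr)(g)\,\phi(g)\,dg .
\]
The aim of this section is the following result.

\begin{prop}\label{p:two}
$\mathcal C_1$ is not identically zero.
\end{prop}

Write $W_{n+q}=\mathbb E\oplus W_n$ with $\dim\mathbb E=2q$, and put $\fg=\mathfrak{sp}(W_{n+q})$. For $f\in\mathfrak{sp}(\mathbb E)$ put $\chi_f(\exp y)=\psi(\tr(fy))$. Conjugation by $\Sp(\mathbb E)(F)$ affects none of the vanishing statements below, so we may choose symplectic bases of $\mathbb E$ freely.

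\subsection{Root exchange}
\begin{defn}
Let $V$ be a unipotent subgroup of $\Sp(W_{n+q})$ normalized by $\Sp(W_n)$. Let $\chi$ be a character of $[V]$ invariant under $\Sp(W_n)(\A)$, and let $\vi^{V,\chi}$ be the corresponding Fourier coefficient. We call $(V,\chi)$ \emph{null} if
\[
\int_{[\Sp(W_n)]}\vi^{V,\chi}(g)\phi(g)\,dg=0\qquad\text{for all }\vi\in\cE,\ \phi\in\pi .
\]
\end{defn}

The next lemma is a variant of \cite[Lemma 7.1]{GRS} which keeps track of $\pi$.

\begin{lem}\label{l:ex}
Let $\fc\oplus\fp\oplus\fq$ be the Lie algebra of a unipotent subgroup, with all three summands stable under $\Sp(W_n)$ and with derived algebra contained in $\fc$. Let $\chi$ be an invariant character of $[\exp\fc]$ which is trivial on $[\fc,\fc+\fp+\fq]$, $[\fp,\fp]$ and $[\fq,\fq]$. Assume that the pairing $\chi(\exp[x,y])$ on $\fp\times\fq$ has no kernel in $\fq$. Let $\chi_\fp$ and $\chi_\fq$ be any invariant extensions of $\chi$ to $[V_\fp]$ and $[V_\fq]$, where $V_\fp=\exp(\fc+\fp)$ and $V_\fq=\exp(\fc+\fq)$.

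If $(V_\fq,\chi_\fq)$ is null, then so is $(V_\fp,\chi_\fp)$.
\end{lem}

\begin{proof}
We first reduce to the case of a perfect pairing. Let $\fp_0$ be the kernel of the pairing in $\fp$. Expand $\vi^{V_\fq,\chi_\fq}$ along $[\fp_0]$ as $\sum_{\mu\in\fp_0^*(F)}\vi_\mu$, with $\mu=0$ corresponding to $\chi_\fp$. By uniform moderate growth, $\sum_\mu|\vi_\mu(g)|$ has moderate growth.

Let $\eta\geq0$ be a test function of mass one on $\fp_0(F_\infty)$. Convolving $\vi$ on the right with $\eta\chi_\fp^{-1}$ multiplies $\vi_\mu(g)$ by $\hat\eta(g^{-1}\mu)$. As $\eta$ is dilated, these multipliers stay bounded by $1$, and they tend to $0$ for $\mu\neq0$. Since $\phi$ is rapidly decreasing, dominated convergence shows that $\vi_0$ pairs to zero with $\phi$. So we may replace $\fc$ by $\fc+\fp_0$, and $\fp$ by an invariant complement of $\fp_0$.

Now the pairing is perfect, so $\fq(F)$ permutes the extensions of $\chi$ to $[V_\fp]$ simply transitively. Fourier expansion along $[\fp]$ gives
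\[
\vi^{V_\fq,\chi_\fq}(g)=\int_{\fq(\A)}\vi^{V_\fp,\chi_\fp}(\exp(y)g)\,\chi_\fq(\exp y)^{-1}dy .
\]
Apply this to the convolution of $\vi$ with $\eta\chi_\fp^{-1}$, where $\eta\in C_c^\infty(\fp(\A))$. Since $g$ acts on $\fq$ with determinant one, the right side becomes
\[
\int_{\fq(\A)}\hat\eta(y)\,\vi^{V_\fp,\chi_\fp}(g\exp y)\,\chi_\fq(\exp y)^{-1}dy .
\]
The integral of this against $\phi$ converges absolutely, and it vanishes for all $\eta$. Hence the continuous function $y\mapsto\int\vi^{V_\fp,\chi_\fp}(g\exp y)\phi(g)\,dg$, which has moderate growth, is zero.
\end{proof}

\subsection{Coefficients attached to the partition $(q,q,1^{2n})$}\label{ss:qq}
Let $\mathbb E=X\oplus X^*$ be a polarization, and let $f\in\mathfrak{gl}(X)\subset\mathfrak{sp}(\mathbb E)$ be regular nilpotent on $X$. Let $h\in\mathfrak{gl}(X)$ be a neutral element for $f$, so that $[h,f]=-2f$. Let $\zeta$ act by $1$ on $X$ and by $-1$ on $X^*$. As $q$ is odd, all weights of $h$ are even.

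For real $t\geq0$, let $V_t$ be the unipotent group whose Lie algebra is the sum of the eigenspaces of $\operatorname{ad}(h+t\zeta)$ on $\fg$ with eigenvalue $>1$. Then $\chi_f$ is a character of $[V_t]$. Call $t$ \emph{critical} if $1$ is an eigenvalue. There are finitely many critical values, and $0$ is not one of them. We write $V_{t-}$ and $V_{t+}$ for the groups just before and just after $t$.

\begin{lem}\label{l:Vt}
For every non-critical $t\geq0$, the pair $(V_t,\chi_f)$ is not null.
\end{lem}

\begin{proof}
For large $t$, the pair $(V_t,\chi_f)$ is conjugate to $(U_q,\chi)$, so it is not null by Proposition~\ref{p:res}. It remains to cross the critical values downwards, which we do as in \cite{GGS}.

Let $t$ be critical, and let $\fc$ be the Lie algebra of $V_t$. Write the eigenspace of eigenvalue $1$ as $\fp\oplus\fq$, where $\zeta$ has positive weights on $\fp$ and negative weights on $\fq$. Then $V_{t+}=V_\fp$ and $V_{t-}=V_\fq$. The linear form $\tr(f\,\cdot)$ is supported in $h$-weight $2$ and $\zeta$-weight $0$. This gives the conditions on brackets in Lemma~\ref{l:ex}.

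If $y\in\fq$ is orthogonal to $\fp$, then it is orthogonal to $\fp+\fq$, so $[f,y]=0$. But the weights of $h$ on $\fq$ are positive, and $\operatorname{ad}f$ is injective on positive weight spaces. So $y=0$. By Lemma~\ref{l:ex}, if $(V_{t+},\chi_f)$ is not null, then neither is $(V_{t-},\chi_f)$.
\end{proof}

\subsection{Unfolding the composite}\label{ss:chains}
Let $a_i,a_i^*$ $(1\le i\le\ell)$ and $b_j,b_j^*$ $(1\le j\le\ell')$ be a symplectic basis of $\mathbb E$. Let $A$ and $B$ be the spans of the $a_i$ and of the $b_j$. Let $T\in\mathfrak{gl}(A+B)$ act on $a_i$ and on $b_i$ by $2i-1$. For $\kappa\in F^\times$, let $f_0\in\mathfrak{sp}(\mathbb E)$ be the element of $T$-weight $-2$ with
\begin{equation}\label{e:f0}
f_0a_{i+1}=a_i,\qquad f_0b_{j+1}=b_j,\qquad f_0a_1=\kappa a_1^*,\qquad f_0b_1=-\kappa b_1^* .
\end{equation}
Put $f_1=a_\ell b_{\ell+1}^*$ if $\ell'=\ell+1$, and $f_1=0$ if $\ell'=\ell-1$. Finally put
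\[
V^\natural=\exp\bigl(\fg^T_{\geq2}+(a_1+b_1)W_n\bigr),
\]
where $\fg^T_{\geq2}$ is the sum of the weight spaces of $T$ of weight $\ge2$.

\begin{lem}\label{l:chains}
There is a constant $c\in F^\times$, independent of $\kappa$, with the following property. If $(V^\natural,\chi_{f_0+f_1})$ is not null, then $\mathcal C_{c\kappa}\neq0$.
\end{lem}

\begin{proof}
Form the first descent with the ordered basis $a_\ell,\dots,a_1$, and the second with $b_{\ell'},\dots,b_1$. Choose $\alpha=c\kappa$ and the generic characters so that the root groups of $a_1^2$, $b_1^2$, $a_{i+1}a_i^*$ and $b_{j+1}b_j^*$ act on the theta series by $\chi_{f_0}^{-1}$. Assume that $\mathcal C_\alpha=0$.

\textbf{Step 1: Removing the theta series.}
Apply \eqref{e:theta} to the first descent, with $\mathbb L=B$. This removes the root groups of the $a_1b_j^*$ from the integration. What remains is a product of two theta series for $W_n$, with opposite additive characters. Such products span a dense subspace of the theta series of $a_1W_n\oplus b_1W_n$. In this space, $(a_1+b_1)W_n$ is an $\Sp(W_n)$-stable Lagrangian, and we apply \eqref{e:theta} to it.

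To describe the result, let $L_0\subset A+B$ be the common kernel of $a_1^*$ and $b_1^*$, and put
\[
\mathfrak u=\Sym^2(A+B)+\bigl(L_0+F(a_1+b_1)\bigr)W_n,\qquad \mathfrak r=\Hom(A+B,L_0)\subset\mathfrak{gl}(A+B).
\]
Then $\mathfrak r$ normalizes $\mathfrak u$, and $\tr(f_0\,\cdot)$ vanishes on $[\mathfrak u+\mathfrak r,\mathfrak u]$. Let $\zeta'\in\mathfrak{gl}(A+B)$ be the projection onto $A$. For $t\geq0$, let $\mathfrak r_t$ be the sum of the eigenspaces of $\operatorname{ad}(T+t\zeta')$ on $\mathfrak r$ with eigenvalue $>1$, and put $V'_t=\exp(\mathfrak u+\mathfrak r_t)$.

For large $t$, the algebra $\mathfrak r_t$ is spanned by the $a_ia_j^*$ and $b_ib_j^*$ with $i>j$, and all the $a_ib_j^*$ with $i\geq2$. So $V'_t$ is exactly the group left after the two unfoldings. Hence $(V'_t,\chi_{f_0})$ is null for large $t$.

\textbf{Step 2: Lowering $t$.}
The group $V_t'$ changes only at the odd integers $t=2k-1$, $k\geq1$. As $t$ decreases through such a value, its Lie algebra loses $\fq$ and gains $\fp$, where
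\[
\fq=\langle a_ib_{i+k-1}^*:\ 2\le i\le\ell,\ i+k-1\le\ell'\rangle,\qquad
\fp=\langle b_{i+k}a_i^*:\ 1\le i\le\ell,\ i+k\le\ell'\rangle .
\]
The conditions on brackets in Lemma~\ref{l:ex} hold by weight considerations. Let $y=\sum_iy_i\,a_ib_{i+k-1}^*\in\fq$, and put $y_1=0$. For each index $i$ in this sum, $b_{i+k-1}a_{i-1}^*$ lies in $\fp$, and its pairing with $y$ is a non-zero multiple of $y_i-y_{i-1}$. So the pairing has no kernel in $\fq$, and Lemma~\ref{l:ex} applies.

For $k>1$ we extend the character to $\fp$ by $\chi_{f_0}$. For $k=1$ we extend it by $\chi_{f_0+f_1}$. This is allowed because $\tr(f_1\,\cdot)$ is supported on the root space of $b_{\ell+1}a_\ell^*$, which lies in this last $\fp$. Since $V'_t=V^\natural$ for $0\le t<1$, the pair $(V^\natural,\chi_{f_0+f_1})$ is null.
\end{proof}

\subsection{Proof of Proposition~\ref{p:two} for $G=\Sp$}
Here $\ell'=\ell+1$ and $q=2\ell+1$. Choose $\kappa$ with $c\kappa=1$, and put $f=f_0+f_1$. Up to non-zero scalars, $f$ acts by the two chains
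\begin{gather*}
b_{\ell+1}\mapsto b_\ell+a_\ell\mapsto\dots\mapsto b_1+a_1\mapsto b_1^*-a_1^*\mapsto\dots\mapsto b_\ell^*-a_\ell^*\mapsto0,\\
b_\ell-a_\ell\mapsto\dots\mapsto b_1-a_1\mapsto b_1^*+a_1^*\mapsto\dots\mapsto b_\ell^*+a_\ell^*\mapsto b_{\ell+1}^*\mapsto0 .
\end{gather*}
They span complementary Lagrangians $X$ and $X^*$ of $\mathbb E$, so we are in the situation of \S\ref{ss:qq}. The weights of $T$ along the first chain are $q,q-2,\dots,2-q$. Thus $h=T-\zeta$ is neutral for $f$.

The weight $1$ space of $T$ on $\fg$ is $a_1W_n+b_1W_n$, and its part of positive $\zeta$-weight is $(a_1+b_1)W_n$. Hence $V^\natural=V_{1+}$. Lemmas~\ref{l:Vt} and~\ref{l:chains} give $\mathcal C_1\neq0$. \qed

\subsection{Proof of Proposition~\ref{p:two} for $G=\Mp$}
Here $\ell'=\ell-1$. Start with $X,X^*,f,h,\zeta$ as in \S\ref{ss:qq}. Let $\fg_{i,j}$ be the subspace of $\fg$ of $h$-weight $i$ and $\zeta$-weight $j$.

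\textbf{Step 1: Raising the orbit.}
This step is the argument of \cite{JLS}. The space $\mathbb E$ is the tensor product of a quadratic space of dimension $q$, on which $f$ and $h$ act, and a symplectic plane. Let $\SL_2$ be the group of this plane, with standard triple $(e,\zeta,x)$. Thus $e\in\fg_{0,2}$, and $x\in\fg_{0,-2}$ maps $X$ onto $X^*$ and kills $X^*$. The group $\SL_2$ fixes $(V_0,\chi_f)$. Since $q$ is odd, its preimage in $\Mp(W_{n+q})(\A)$ is the non-split cover.

By Lemma~\ref{l:Vt}, for some $\vi$ and $\phi$ the function
\[
\gamma\longmapsto\int_{[\Sp(W_n)]}\vi^{V_0,\chi_f}(\gamma g)\phi(g)\,dg
\]
is a non-zero genuine automorphic function on this cover. It is not equal to its constant term along $\exp(Fe)$. If it were, it would be left invariant under the adelic points of both root groups, and the group they generate contains the non-trivial element of the kernel of the covering map. So there is $\beta\in F^\times$ such that, with $f'=f+\beta x$, the pair $(V_0\exp(Fe),\chi_{f'})$ is not null.

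\textbf{Step 2: One more exchange.}
Put
\[
\fp=\fg_{2,-2},\qquad \fq=\{y\in\fg_{0,2}:\tr(xy)=0\},\qquad \fc=Fe+\sum_{i\geq2,\ (i,j)\neq(2,-2)}\fg_{i,j}.
\]
Then $V_\fp=V_0\exp(Fe)$ and $V_\fq=V_{1-}$. The derived algebra of $\fc+\fp+\fq$ lies in $\fc$ and has positive $h$-weights. So the only brackets on which $\chi_{f'}$ can be non-trivial are those between $\fg_{0,2}$ and $\fg_{2,-2}$, where it agrees with $\chi_f$. The kernel of this pairing in $\fg_{0,2}$ is the centralizer of $f$ there, which is $Fe$. By Lemma~\ref{l:ex}, the pair $(V_{1-},\chi_{f'})$ is not null.

\textbf{Step 3: Identifying the two chains.}
Put $T=h+\zeta$, and let $\mathbb E_j$ be its weight spaces on $\mathbb E$. The weights are $\pm q$ once and $\pm1,\pm3,\dots,\pm(q-2)$ twice. The element $f'$ has weight $-2$, and
\[
(f')^j=f^j+j\beta f^{j-1}x .
\]
For odd $j\le q-2$, the map $(f')^j:\mathbb E_j\to\mathbb E_{-j}$ is triangular for the decomposition $X\oplus X^*$, with non-zero diagonal entries. For $j=q$ it is $q\beta f^{q-1}x\neq0$. So all these maps are bijective, and $T$ is neutral for $f'$.

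Thus $\mathbb E$ is the orthogonal sum of two irreducible $\mathfrak{sl}_2$-modules, of dimensions $q+1=2\ell$ and $q-1=2\ell'$. Choose weight vectors $a_i$ and $b_j$ in them, of weights $2i-1$ and $2j-1$, with $f'a_{i+1}=a_i$ and $f'b_{j+1}=b_j$. The quadratic form $\langle f'u,u\rangle$ on $\mathbb E_1$ is non-degenerate and diagonal in the basis $a_1,b_1$. It vanishes on the line $\mathbb E_1\cap X^*$, because $f'$ preserves $X^*$. Rescale the $b_j$ so that $a_1+b_1$ spans this line.

Then $f'$ has the form \eqref{e:f0} for some $\kappa$, and $V_{1-}=V^\natural$. By Lemma~\ref{l:chains}, $\mathcal C_\alpha\neq0$ for some $\alpha$. In particular $D_\ell^{\psi_\alpha}$ is non-zero on $\cE$. By Proposition~\ref{p:local}(2), $\alpha$ is a square. Hence $\mathcal C_1\neq0$. \qed

\section{\textbf{Non-tempered GGP conjecture}}\label{s:ggp}

\subsection{The intermediate descent}
Let $\mathcal D$ be the span of the functions $D_\ell^\psi(\vi,\Phi)$ on $G'_m(\A)$, for $\vi\in\cE$. These functions are smooth and of uniform moderate growth, and $\mathcal D$ is stable under translation and differentiation. Call a subset $I\subset\{1,\dots,p\}$ \emph{admissible} if $d_i\geq1$ for all $i\in I$.

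\begin{prop}\label{p:L2}
\begin{enumerate}
\item $\mathcal D$ is contained in the discrete spectrum of $G'_m$, and its closure is a sum of members of $\Pi_N$.
\item Let $j\ge1$. Suppose that the constant term along $P_j$ of an element of $\mathcal D$ is not orthogonal to a cuspidal representation $\sigma$ of $G'_{m-j}$. Then $\sigma$ has parameter $(N_I)^-$ for some admissible $I$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\subset W_m$ be isotropic of dimension $j$, and let $A$ be the $\ell$-dimensional isotropic space that defines $D^\psi_\ell$. By continuity we may take $\Phi=\Phi_1\otimes\Phi_2$ with $\Phi_1\in\mathcal S(Z^*(\A))$.

We use the tower formula \cite[Theorem 7.8]{GRS}. It expresses the constant term of $D_\ell^\psi(\vi,\Phi)$ along $P(Z)$ as a sum of terms indexed by $0\le k\le j$. The $k$-th term is obtained by summation and integration from the coefficients $D^\psi_{\ell+k}$ of constant terms of translates of $\vi$ along $P_{j-k}$. Here the constant term along $P_0$ is $\vi$ itself. We have $\ell(N_I)\le\ell$ for every $I$. So the terms with $k\geq1$ vanish, by Lemma~\ref{l:neg} and Proposition~\ref{p:local}(1). The remaining term gives, for $g\in G'_{m-j}(\A)$,
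\begin{equation}\label{e:tower}
D_\ell^\psi(\vi,\Phi)_{P(Z)}(g)=\int_{\Hom(Z,A)(\A)}\Phi_1(\iota(y))\,D_\ell^\psi\bigl((y\cdot\vi)_{P(Z)},\Phi_2\bigr)(g)\,dy .
\end{equation}
Here $y$ is viewed as a unipotent element of $\GL(A+Z)$, and $\iota(y)\in Z^*$ is its last coordinate.

Insert the decomposition of Lemma~\ref{l:neg}. If $I$ is not admissible, then $q(N_I)<q$, and $q(N_I)\le q-2$ when $G=\Sp$. In both cases $\ell(N_I)<\ell$, so this $I$ contributes nothing. If $I$ is admissible, then $q(N_I)=q$ and $\omega(N_I)=\mathbf 1$, so Proposition~\ref{p:local}(2) applies. Hence \eqref{e:tower} is killed by the product of the maximal ideals of the unramified Hecke algebra attached to the $(N_I)^-$ with $I$ admissible. This proves (2).

Next, apply \eqref{e:tower} to the translates of $\vi$ and $\Phi$ by a positive scalar $a\in\GL(Z)$. The Weil representation contributes $|a|^{j/2}$. The change of variable in $y$ contributes $|a|^{-j\ell}$, which cancels the ratio $|a|^{j\ell}$ between the characters $\delta_{P(Z)}^{1/2}$ of $G_{n+q}$ and of $G'_m$. So the normalized constant term is an exponential polynomial in $a$, with exponents among the numbers
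\[
\sum_{i\in I}r_i\Bigl(\frac12-z_i\Bigr)=-\frac12\sum_{i\in I}r_id_i<0,\qquad I\ \text{admissible},\quad \sum_{i\in I}r_i=j .
\]

This holds for every maximal parabolic subgroup. Therefore the normalized constant term of $\vi'\in\mathcal D$ along any proper standard parabolic $Q$ is an exponential polynomial on the split centre of the Levi factor, and it decays exponentially on the positive cone. By Arthur's inversion formula \cite[Lemma 1.5]{Ar1}, $\vi'$ is a sum over $Q$ of truncations of $\vi'_Q$, cut off to translates of these cones. The truncations are rapidly decreasing modulo the split centre \cite[Lemma 1.4]{Ar1}. Hence $\vi'$ is square-integrable, as in \cite[I.4.11]{MW2}.

By Proposition~\ref{p:local}(2), $\vi'$ is a Hecke eigenfunction at almost all places, with the Satake parameters of $(N^+)^-=N$. The continuous spectrum contains no such eigenfunction, so (1) follows.
\end{proof}

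\subsection{Proof of Theorem~\ref{A}}
By Proposition~\ref{p:two}, there are $\vi'\in\mathcal D$, $\phi\in\pi$ and $\Phi'$ with
\begin{equation}\label{e:nz}
\FJ_\psi(\vi',\phi,\Phi')\neq0 .
\end{equation}
All derivatives of $\vi'$ lie in $\mathcal D$, so $\vi'$ is a smooth vector of the $L^2$-space. By Proposition~\ref{p:L2}(1), it is an orthogonal sum of smooth vectors in members of $\Pi_N$. This sum converges in every $L^2$-Sobolev norm. By Sobolev's inequality and the rapid decay of $\phi$, the functional $\FJ_\psi(\cdot,\phi,\Phi')$ is continuous for these norms. It is therefore non-zero on some $\sigma\in\Pi_N$. \qed

\subsection{Proof of Theorem~\ref{B}}
Decompose the function $\vi'$ of \eqref{e:nz} according to cuspidal data \cite[II.2.4]{MW2}. By the same continuity, the period is non-zero on its projection to the subspace $L^2_{\mathfrak X}$ for some datum $\mathfrak X$. Let $\sigma$ be the cuspidal representation of $G'_{m-j}$ that occurs in $\mathfrak X$. If $j=0$, we are done, with all $\epsilon_i=1$.

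Let $j\geq1$. By Proposition~\ref{p:L2}(2), $\sigma$ has parameter
\[
(N_I)^-=\bbox_{i\notin I}\tau_i\boxtimes[d_i]\ \boxplus\ \bbox_{i\in I}\tau_i\boxtimes[d_i-2]
\]
with $I$ admissible. This has the required form. Suppose that no cuspidal realization of $\sigma$ forms a distinguished pair with $\pi$. We shall show that the period vanishes on the smooth pseudo-Eisenstein series attached to $\mathfrak X$. These are dense in $L^2_{\mathfrak X}$, and the period composed with convolution by a test function is $L^2$-continuous. So this will be a contradiction.

Such a series has the form $\sum_{\gamma\in P_j(F)\backslash\Sp(W_m)(F)}\Xi(\gamma g)$. The function $\Xi$ is left invariant under the unipotent radical of $P_j$, and it is cuspidal and $\sigma$-isotypic on $G'_{m-j}$. The period unfolds, with absolute convergence, to a sum over the orbits of $H=U_{\ell'}\rtimes\Sp(W_n)$ on isotropic subspaces $Z\subset W_m$ of dimension $j$. By the Bruhat decomposition we may take
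\[
Z=\langle e_i:k_i=1\rangle\oplus Z_0\oplus\langle e_i^*:k_i=-1\rangle,
\]
where $k_1,\dots,k_{\ell'}\in\{1,0,-1\}$ and $Z_0\subset W_n$ is isotropic. The contribution of $Z$ has an inner integral over $[H\cap P(Z)]$.

If $k_i>k_{i+1}$ for some $i$, or if $k_{\ell'}=1$, then the root group of $e_ie_{i+1}^*$ or of $e_{\ell'}^2$ lies in the unipotent radical of $P(Z)$. It acts on the theta series by a non-trivial character, so the contribution is zero. We may therefore assume that $(k_i)=(-1,\dots,-1,0,\dots,0)$. Let $U(Z_0)$ be the unipotent radical of the stabilizer of $Z_0$ in $\Sp(W_n)$. There are three cases.

\emph{Case 1: $Z_0=0$.} The group $H\cap P(Z)$ is the product of a maximal unipotent subgroup of $\GL(Z)$ and the group $U_{\ell'-j}\rtimes\Sp(W_n)$. The integral over the second factor is a period of $(\sigma,\pi)$, so it is zero.

\emph{Case 2: $Z_0\ne0$ and $k_{\ell'}=0$.} The unipotent radical of $P(Z)$ contains $\exp(e_{\ell'}Z_0)$ and $U(Z_0)$. Integration over the first group makes the theta series left invariant under $U(Z_0)(\A)$. Integration over the second then gives a constant term of $\phi$, which is zero.

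\emph{Case 3: $Z_0\neq0$ and all $k_i=-1$.} Now $W_n=Z_0\oplus W_{m-j}\oplus Z_0^*$, and $J=U(Z_0)\rtimes\Sp(W_{m-j})$ is normal in $H\cap P(Z)$. Consider the integral over $[J]$, and write the theta series in the mixed model as a sum over $\mu\in Z_0^*(F)$. The term $\mu=0$ contains a constant term of $\phi$, so it vanishes. A term with $\mu\neq0$ is the value at $a=1$ of a function
\[
a\longmapsto\int_{[\Sp(W_{m-j})]}\int_{[U(Z_0)]}\phi_\sigma(g)\,\phi_1(uga)\,\theta_{\Phi_2}(ug)\,du\,dg .
\]
Here $\phi_\sigma$ is a $\sigma$-isotypic cusp form, $\phi_1\in\pi$, and $\Phi_2$ lies in the fibre at $\mu$. The variable $a$ runs over the mirabolic subgroup of $\GL(Z_0)$ that fixes $\mu$.

This function is automorphic on the mirabolic subgroup, and it is cuspidal because $\phi_1$ is. By the definition of $\nu_{\psi^{-1}}$, its Whittaker coefficients are periods $\FJ_\psi$ of $(\pi,\sigma)$, so they vanish. By the Fourier expansion of Piatetski-Shapiro and Shalika, the function is zero.

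All contributions vanish, which is the required contradiction. \qed

\subsection{Two complements}
The vanishing of a central value prevents a tempered pair from being distinguished. Theorem~\ref{B} shows that a non-tempered cuspidal pair is then distinguished instead.

\begin{cor}
In Theorem~\ref{B}, suppose that $M=\tau$ is cuspidal, that $\dim Y\geq2$, and that $L(\frac12,\tau\times Y)=0$. Then every cuspidal $\pi\in\Pi_\tau$ has a non-zero Fourier--Jacobi period with a cuspidal representation of parameter $\tau\boxtimes[1]\boxplus Y$.
\end{cor}

\begin{proof}
The only other parameter that Theorem~\ref{B} allows is $Y$. It is excluded by the tempered theorem of Yamana \cite{Y} and Haan \cite[Theorem 4]{H}, according to which a distinguished pair with tempered parameters $\tau$ and $Y$ has $L(\frac12,\tau\times Y)\neq0$. (Through these references, the corollary depends on the endoscopic classification.)
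\end{proof}

\begin{rem}
In \cite[Conjecture 1.1]{H} the existence assertion is stated for the associated $L$-packets. It has to be read with $A$-packets, as in Conjecture~\ref{conj} and Theorem~\ref{A}. To see this, let $\tau$ come from a holomorphic newform on $\mathrm{PGL}_2$ with root number $-1$, and take $M=\tau$ and $N=\tau\boxtimes[1]\boxplus\mathbf 1$. Both $A$-packets are non-empty. The numerator and the denominator of $L(z,M,N)$ both have order $\operatorname{ord}_{s=1/2}L(s,\tau)-2$ at $z=0$, so $L(0,M,N)\neq0$. But the associated $L$-packet of $N$ consists of a single Langlands quotient with trivial component group character, and the root number excludes it from the discrete spectrum.
\end{rem}

\begin{thebibliography}{GGP2}
\bibitem[Ar1]{Ar1} J. Arthur, \emph{A trace formula for reductive groups II: applications of a truncation operator}, Compositio Math. 40 (1980).
\bibitem[Ar2]{Ar2} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.
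\bibitem[Boi]{Boi} P. Boisseau, \emph{Residues of Rankin--Selberg zeta integrals and the split non-tempered Gan--Gross--Prasad conjectures}, arXiv:2511.21798.
\bibitem[CCW]{CCW} R. Chen, J. Q. Chong and C. Wang, \emph{Non-tempered GGP conjecture for classical groups: the Bessel case}, arXiv:2611.20494.
\bibitem[GGP1]{GGP1} W. T. Gan, B. H. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[GGP2]{GGP2} W. T. Gan, B. H. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compositio Math. 156 (2020).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\Mp_{2n}$}, Ann. of Math. 188 (2018).
\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, \emph{On correspondences between certain automorphic forms on $\Sp_{4n}(\A)$ and $\widetilde{\Sp}_{2n}(\A)$}, Israel J. Math. 192 (2012).
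\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GGS]{GGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compositio Math. 153 (2017).
\bibitem[H]{H} J. Haan, \emph{Fourier--Jacobi periods and the non-tempered Gan--Gross--Prasad conjecture for $\Mp_{2n}\times\Sp_{2m}$}, arXiv preprint, first posted January 2022.
\bibitem[HK1]{HK1} J. Haan and S. Kwon, \emph{Special periods and some non-tempered cases of the Gan--Gross--Prasad conjecture}, arXiv:2605.04389.
\bibitem[HK2]{HK2} J. Haan and S. Kwon, \emph{Bessel periods and theta correspondence for orthogonal groups}, arXiv:2612.11392.
\bibitem[Ik]{Ik} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. 154 (2001).
\bibitem[JS1]{JS1} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).
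\bibitem[JS2]{JS2} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem[JLS]{JLS} D. Jiang, B. Liu and G. Savin, \emph{Raising nilpotent orbits in wave-front sets}, Represent. Theory 20 (2016).
\bibitem[Liu]{Liu} B. Liu, \emph{On extension of Ginzburg--Jiang--Soudry correspondence to certain automorphic forms on $\Sp_{4mn}(\A)$ and $\widetilde{\Sp}_{4mn\pm2n}(\A)$}, arXiv:1309.6240.
\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics 113, 1995.
\bibitem[PS]{PS} I. I. Piatetski-Shapiro, \emph{On the Saito--Kurokawa lifting}, Invent. Math. 71 (1983).
\bibitem[Sh]{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
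\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem[Y]{Y} S. Yamana, \emph{Periods of automorphic forms: the trilinear case}, J. Inst. Math. Jussieu 17 (2018).
\end{thebibliography}

\end{document}
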